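\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathbf K}
\newcommand{\KMW}{\mathbf K_2^{\mathrm{MW}}}
\newcommand{\Lr}{\mathrm L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\piA}[1]{\pi_{#1}^{\mathbb A^1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sper}{Sper}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
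\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title[Motivic homotopy types of line complements]{The motivic homotopy type of the complement of an embedded affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the $\A^1$-homotopy type of the complement of every
closed embedding of the affine line into affine three-space over a
perfect field. The normal map to the punctured affine plane is the
pullback of its real \'etale localization. It is therefore an
$\A^1$-weak equivalence whenever the field is not formally real,
in particular over $\C$ and in every positive characteristic.
In general, the fundamental sheaf is an extension of $\KMW$ by
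the commutator subgroups of the real knot groups, and the higher
homotopy sheaves are those of the punctured plane. Over $\R$,
two complements are $\A^1$-weakly equivalent exactly when their
knot groups are isomorphic. This extends the theorem of Frolov and
Dorofeev on the fundamental sheaf over $\C$ and answers their
questions about other fields. The proof rests on a Nakayama lemma
for nonabelian strongly $\A^1$-invariant sheaves.
\end{abstract}
\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{sec:introduction}

In this paper we compute the motivic homotopy type of the complement
of an affine line in affine three-space. Let $k$ be a perfect field
and let $i:\A^1_k\hookrightarrow\A^3_k$ be a closed embedding with
image $C$. The ideal of $C$ has two generators $F_1,F_2$
\cite[Theorem~2.6]{WW26}. They define the \emph{normal map}
\[
 \phi=(F_1,F_2):X=\A^3_k\setminus C\longrightarrow
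 M=\A^2_k\setminus\{0\}.
\]

Frolov and Dorofeev proved that, for $k=\C$, this map identifies
$\piA1(X)$ with $\piA1(M)=\KMW$ \cite[Theorem~0.1]{FD26}.
Their theorem leaves the higher homotopy sheaves open. Although
$\Sigma\phi$ is an equivalence, the motivic Whitehead theorem
\cite{ABH25} also requires the fundamental sheaf to act nilpotently
on them. Nor can their theorem hold over every field, since every
classical knot has a real polynomial parametrization \cite{Shastri}.

Our main result is that real knots account for the entire difference
between $X$ and $M$. Let $\Lr$ denote real \'etale localization
\cite{ABEH25}. It records the real points of a variety at all
orderings of $k$; see Section~\ref{subsec:real}.

\begin{theorem}\label{thm:main}
For every perfect field $k$ and every closed embedding
$i:\A^1_k\hookrightarrow\A^3_k$, the square of motivic spaces
\[
 \begin{array}{ccc}
 X&\longrightarrow&\Lr X\\
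 {\scriptstyle\phi}\big\downarrow&&\big\downarrow{\scriptstyle\Lr\phi}\\
 M&\longrightarrow&\Lr M
 \end{array}
\]
is cartesian. If $k$ is not formally real, then $\phi$ is an
$\A^1$-weak equivalence.
\end{theorem}

The second assertion applies to $\C$, to $\mathbb Q(\sqrt{-1})$,
to $\mathbb Q_p$, and to all perfect fields of positive
characteristic, including finite fields and characteristic two.

For the remaining fields the theorem gives an explicit answer.
Each ordering $\alpha$ of $k$, with real closure $k_\alpha$,
determines a knot $C(k_\alpha)\subset k_\alpha^3$. The knot groups
$\Pi_\alpha$ are the stalks of a sheaf $\Pi$ on the space $\Sper k$
of orderings. Write $\Pi'$ and $\Pi''$ for its first two derived
subgroups. A sheaf $A$ on $\Sper k$ gives a Nisnevich sheaf
$\underline A$ on $\Sm_k$, whose sections over $V$ are the sections
of $A$ over the real spectrum of $V$. For $k=\R$ these are
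the locally constant functions $V(\R)\to A$.

\begin{theorem}\label{thm:sheaves}
In the situation of Theorem~\ref{thm:main},
\[
 \piA1(X)\cong\KMW\times_{\underline\Z}\underline\Pi
       \cong\underline{\Pi'}\rtimes\KMW,
 \qquad
 \piA n(X)\cong\piA n(M)\quad(n\ge2).
\]
Here $\Pi\to\Z$ is abelianization, and $\KMW\to\underline\Z$ sends
$[a][b]$ to the characteristic function of $\{a<0,\ b<0\}$.
\end{theorem}

The proof has three steps. First, an arbitrary finite plane projection
of $C$ shows that $\piA1(X)$ is generated by finitely many families
parametrized by tori. No general position is needed. Second, we prove
a Nakayama lemma for groups with such generators. It shows that the
kernel $P$ of $\phi_*$ is the image of the map
$\rho:P_{-1}\to P$ which evaluates a family at $-1$. Third, the same
lemma shows that the cohomology of $X$ in degrees at least two vanishes
for all local coefficients killed by $\rho$. Obstruction theory then
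makes $\rho$ invertible on the whole homotopy fiber of $\phi$.
A connected space with this property is real \'etale local, by a
theorem of Asok, Bachmann, Elmanto, and Hopkins.

The first consequence is a motivic form of the classical recognition
theorem for the unknot.

\begin{corollary}\label{cor:unknot}
The following conditions are equivalent:
\begin{enumerate}
\item $\phi$ is an $\A^1$-weak equivalence;
\item $\piA1(X)$ is abelian;
\item the knot $C(k_\alpha)$ is trivial for every ordering $\alpha$ of $k$.
\end{enumerate}
They hold for all embeddings over $k$ if and only if $k$ is not
formally real.
\end{corollary}

\begin{proof}
Clearly (i) implies (ii). Since $\Sper k$ is profinite,
Theorem~\ref{thm:sheaves} makes every $\Pi_\alpha$ a quotient of
$\piA1(X)(k)$. A knot with abelian group is trivial \cite{Pap57},
so (ii) implies (iii). Under (iii) one has $\Pi'=1$, and $\phi$ is an
isomorphism on all homotopy sheaves. Finally, Shastri's trefoil
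$(t^3-3t,\ t^4-4t^2,\ t^5-10t)$ is defined over $\mathbb Q$ and
violates (iii) over every formally real field.
\end{proof}

This answers Questions~0.5 and~A.4 of \cite{FD26}, on other ground
fields and on characteristic two. It also answers their descent
Question~10.6 affirmatively: over $\C(s)$ the normal map is an
equivalence, so its right inverse is a left inverse.

Wendt and Wittich attach to an embedding the \emph{first Alexander
sheaf} $\mathbf H_1^{\A^1}(\widetilde X)$, where $\widetilde X$ is the
covering of $X$ with fundamental sheaf $P$ \cite{WW26}. It can now be
computed in all cases.

\begin{corollary}\label{cor:alexander}
The first Alexander sheaf is $\underline{\Pi'/\Pi''}$, the sheaf
associated with the classical Alexander modules. Over $\R$, the
complements of two embedded lines are $\A^1$-weakly equivalent if and
only if their knot groups are isomorphic.
\end{corollary}

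\begin{proof}
The first homology of $\widetilde X$ is the universal strictly
$\A^1$-invariant sheaf receiving a homomorphism from
$P=\underline{\Pi'}$ \cite[Theorem~6.35]{Morel12}. The real spectrum
of a field $K$ is profinite, so
$\underline{\Pi'/\Pi''}(K)$ is the abelianization of $P(K)$.
By Propositions~\ref{quo:cosets} and~\ref{quo:quotient}, the map
$P\to\underline{\Pi'/\Pi''}$ is an epimorphism. Every homomorphism
from $P$ to a strictly invariant sheaf kills its kernel, as one checks
on fields. This proves the first assertion.

Over $\R$, real realization recovers the knot group. Conversely, knot
complements are aspherical, so an isomorphism of groups gives a
homotopy equivalence of real complements. After interchanging
$F_1$ and $F_2$ if necessary, it is compatible with the maps to the
circle. Apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Comparison with earlier work}

Several tools come from \cite{FD26}, where they are developed over
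$\C$: the nonabelian specialization homomorphism, the use of repeated
torus coordinates, and the observation that finitely many constant
symbols generate a nilpotent filtration. There they are applied to
explicit equations at the split nodes of a generic projection.
We replace those equations by Theorem~\ref{gen:theorem}, which
describes the field points of any group generated by torus families.
Its proof is a nonabelian version of Milnor's induction on the degree
of a polynomial \cite[Section~2]{Milnor70}. For the fundamental
sheaves of motivic spheres, generation by symbols was proved by Du
\cite[Theorem~B]{Du26}, who also uses the vanishing of commutators
with repeated entries.

We need to know that images and quotients of strongly invariant groups
are strongly invariant. These facts are due to Wittich and to Du; see
\cite[Theorem~2.3]{Wittich26}, and \cite[Section~2]{Du26} with the
references there. We include a short proof, since its main lemma is
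also needed for sheaves of cosets.

\subsection{Further questions}

Theorem~\ref{thm:main} shows that, over $\C$, no invariant of the
$\A^1$-homotopy type of the complement can obstruct rectifiability.
We make no claim about rectifiability itself. Two extensions of the
theorem are also not proved here.

\begin{question}
Does Theorem~\ref{thm:main} hold over imperfect fields? Does it hold
for closed embeddings $\A^n_k\hookrightarrow\A^{n+2}_k$ with $n\ge2$?
\end{question}

Perfectness enters through homotopy purity at arbitrary points. In
higher dimensions the double locus of a projection is no longer
finite, so our argument does not provide generators parametrized by tori.

\subsection{Organization of the paper}

Section~\ref{sec:reminders} collects the results we cite.
Sections~\ref{sec:specialization}--\ref{sec:nakayama} concern
strongly invariant groups and end with the Nakayama lemma.
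Section~\ref{sec:geometry} contains the geometry of the complement.
Section~\ref{sec:periodicity} proves periodicity of the fiber and
deduces both theorems.

\section{Definitions and reminders on motivic invariants}\label{sec:reminders}

The ground field $k$ is perfect throughout. Sheaves are Nisnevich
sheaves on $\Sm_k$, extended by continuity to essentially smooth
schemes and to field extensions of $k$. A \emph{motivic space} is an
$\A^1$-invariant sheaf of spaces. When we form homotopy sheaves,
fibers, or cofibers, a scheme stands for its motivic localization.
We now omit the superscript $\A^1$ and write $\K=\KMW$.

\subsection{Strong groups and contractions}

A \emph{strong group} is a strongly $\A^1$-invariant sheaf of groups
$Q$; equivalently, $BQ$ is a motivic space. A \emph{strict sheaf} is a
strictly $\A^1$-invariant abelian sheaf. The contraction $Q_{-1}(V)$
consists of the sections of $Q$ on $V\times\Gm$ which are trivial on
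$V\times\{1\}$. A sheaf of sets is \emph{unramified} if restriction
to a dense open subscheme is injective, and is bijective when the
complement has codimension at least two. This property is Nisnevich
local. We use the following results of Morel.

\begin{enumerate}[label=\textup{(M\arabic*)}]
\item The fundamental sheaf of a pointed motivic space is strong.
Abelian strong groups, in particular the higher homotopy sheaves, are
strict. Strong groups are unramified
\cite[Theorems~5.46 and~6.1, Corollary~6.9]{Morel12}.
\item In a fiber sequence of sheaves of spaces with connected
$\A^1$-invariant base, the fiber is $\A^1$-invariant if and only if
the total space is \cite[Lemma~1.9]{Bachmann24}.
\item If $Y$ is a pointed connected motivic space, then
$\Omega_{\Gm}Y$ is connected and
$\pi_n(\Omega_{\Gm}Y)=(\pi_nY)_{-1}$ \cite[Theorem~6.13]{Morel12}.
Hence contraction preserves strong groups and their short exact
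sequences.
\item $M\simeq\Sigma\Gm^{\wedge2}$ and $\pi_1M=\K$
\cite[Theorem~6.40]{Morel12}. Thus every pointed map from
$\Gm^{\wedge2}$ to a strong group factors through the symbol
$[a][b]$ by a unique homomorphism on $\K$.
\end{enumerate}

By (M2), a subgroup $H$ of a strong group $Q$ is strong exactly when
$Q/H$ is $\A^1$-invariant. A subsheaf of an $\A^1$-invariant sheaf of
sets is $\A^1$-invariant. It follows that kernels, preimages, and
intersections of strong subgroups are strong. Extensions of strong
groups are also strong.

\subsection{Torus families and evaluation at \texorpdfstring{$-1$}{-1}}

\begin{definition}
A \emph{family of weight $m\ge1$} in $Q$ over a field $K$ is an element
$z\in Q_{-m}(K)$. We write it as $z(t_1,\ldots,t_m)$; it is trivial
when any $t_l$ equals $1$. Its \emph{values} are the elements
$z(a_1,\ldots,a_m)$, where the $a_l$ are units of an extension of $K$.
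A strong group is \emph{generated} by some families and subgroups if
no proper strong subgroup contains them all.

Let $\rho:Q_{-1}\to Q$ be evaluation at $-1$, and let $\rho Q$ be its
image. We call $Q$ \emph{$\rho$-trivial} if $\rho Q=1$, and
\emph{$\rho$-periodic} if $\rho$ is an isomorphism.
\end{definition}

For $z\in Q_{-2}(V)$, apply (M4) to the strong group $Q(V\times-)$.
The Milnor--Witt relations $[t][t]=[t][-1]=[-1][t]$ give
\begin{equation}\label{eq:two-slots}
 z(t,t)=z(t,-1)=z(-1,t).
\end{equation}
This applies to any two arguments of a family, the others being fixed.

\begin{lemma}\label{rem:rho}
The kernel of $\rho:Q_{-1}\to Q$ is central in $Q_{-1}$ and is
$\rho$-trivial. If $\rho$ has a section, then $Q$ is $\rho$-periodic.
\end{lemma}

\begin{proof}
Let $x,y$ be sections of $Q_{-1}$ with $x(-1)=1$. Applying
\eqref{eq:two-slots} to $[x(s),y(t)]$ gives
$[x(t),y(t)]=[x(-1),y(t)]=1$. A section of $(\ker\rho)_{-1}$ is a
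section $z$ of $Q_{-2}$ with $z(-1,t)=1$. Then $z(t,-1)=1$ as well,
which is the second assertion.

Let $s:Q\to Q_{-1}$ be a homomorphism with $\rho s=\id$. For a section
$x$ of $Q_{-1}$, put $z(u,t)=s(x(t))(u)$. Then $z(-1,t)=x(t)$ and
$z(t,-1)=(s\rho x)(t)$. Hence $s\rho=\id$.
\end{proof}

\subsection{Real \'etale localization}\label{subsec:real}

For a sheaf of spaces $Y$ on $\Sper k$, let $\underline Y(V)$ be its
space of sections over the real spectrum of $V$. We use two parts of
\cite[Theorem~1.1]{ABEH25}.

\begin{enumerate}[label=\textup{(R\arabic*)}]
\item The functor $Y\mapsto\underline Y$ identifies the
$\infty$-topos of sheaves on $\Sper k$ with the category of motivic
spaces satisfying real \'etale descent. We write $\Lr$ for the
localization onto this subcategory.
\item For a pointed connected motivic space $Y$, the space $\Lr Y$ is
the colimit of $Y\to\Gm\wedge Y\to\Gm^{\wedge2}\wedge Y\to\cdots$,
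with transition maps given by $-1\in\Gm(k)$.
\end{enumerate}

The functor $\Lr$ preserves colimits and finite products. If $k$ is
not formally real, then $\Sper k$ is empty and $\Lr Y$ is always
contractible.

\begin{lemma}\label{rem:cartesian}
Let $\cF\to Y\to Y'$ be a fiber sequence of pointed connected motivic
spaces. If all homotopy sheaves of $\cF$ are $\rho$-periodic, then
$Y\simeq Y'\times_{\Lr Y'}\Lr Y$.
\end{lemma}

\begin{proof}
By (M3), evaluation at $-1$ is an equivalence
$\Omega_{\Gm}\cF\to\cF$. The identity of $\cF$ therefore extends over
the colimit in (R2). Thus $\cF$ is a retract of $\Lr\cF$, and so
$\cF\simeq\Lr\cF$.

The map $Y\to Y'$ is the map of homotopy orbits of $\cF\to*$ for the
group $\Omega Y'$. Homotopy orbits are formed from finite products and
a geometric realization, so $\Lr Y\to\Lr Y'$ is the map of homotopy
orbits of $\Lr\cF\to*$ for $\Lr\Omega Y'$. In the $\infty$-topos of
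(R1), such a map has fiber $\Lr\cF$. Hence
$Y\to Y'\times_{\Lr Y'}\Lr Y$ is an equivalence on fibers over the
connected space $Y'$.
\end{proof}

For a smooth variety $V$, the stalk of $\Lr V$ at $\alpha$ is the
homotopy type of the real spectrum of $V_{k_\alpha}$, which is the
semialgebraic homotopy type of $V(k_\alpha)$; see
\cite[Section~7]{ABEH25} and \cite{DK85}. Embeddings of bounded degree
form a semialgebraic family defined over $\mathbb Q$. By Hardt's
triviality theorem \cite[Theorem~9.3.2]{BCR}, the pair
$(k_\alpha^3,C(k_\alpha))$ is semialgebraically homeomorphic to the
extension of a polynomial knot with real algebraic coefficients.
This is the knot meant in the introduction. In particular
$X(k_\alpha)$ is aspherical \cite{Pap57}. We define $\Pi$ as the
fundamental sheaf of $\Lr X$ on $\Sper k$.

\section{Residues and specialization}\label{sec:specialization}

This section constructs a leading-term homomorphism for a strong group
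$Q$. It is the specialization of \cite[Proposition~4.2]{FD26}, and we
follow their deformation argument, which works over any perfect field.

Let $S$ be essentially smooth, and let $u\in\cO(S)$ define an
essentially smooth divisor $S_0$. Put $S_u=S\setminus S_0$.
If $S$ is henselian local with residue field $\kappa$, perfectness of
$k$ gives $S\cong\Spec\kappa\{u,u_2,\ldots,u_d\}$. Braces denote the
henselization of the polynomial ring at the origin.

\begin{lemma}\label{sp:residue}
There is a map of sets $\partial:Q(S_u)\to Q_{-1}(S_0)$, natural in
$Q$ and in $(S,u)$, whose nonempty fibers are the cosets $Q(S)q$.
It satisfies $\partial(r(u))=r|_{S_0}$ for $r\in Q_{-1}(S)$.
If $S$ is henselian local, then $\partial$ is surjective and every
element of $Q(S_u)$ has the form $q_0\,r(u)$, with $q_0\in Q(S)$ and
$r\in Q_{-1}(S)$.
\end{lemma}

\begin{proof}
Homotopy purity \cite[Section~3, Theorem~2.23]{MV99} gives
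$S/S_u\simeq\Sigma\Gm\wedge(S_0)_+$. The fiber of $BQ(S)\to BQ(S_u)$
over the trivial torsor is therefore the set $Q_{-1}(S_0)$. Let
$\partial$ be the boundary map of this fiber sequence. For the pair
$(S\times\A^1,S\times0)$, with the appropriate orientation, it is the
projection of $Q(S\times\Gm)=Q(S)\,Q_{-1}(S)$ onto its second factor.
Pulling back along $(\id,u):S\to S\times\A^1$ proves the formula.
In the henselian case $S$ retracts onto $S_0$, so
$Q_{-1}(S)\to Q_{-1}(S_0)$ is surjective.
\end{proof}

\begin{proposition}\label{sp:sigma}
Let $\cO$ be the local ring of a smooth scheme at a point of
codimension one, or its henselization. Denote its fraction field by
$K$, its residue field by $\kappa$, and a uniformizer by $u$.
There is a homomorphism $\sigma:Q(K)\to Q(\mathbb G_{m,\kappa})$
which sends $c(u)$ to the reduction $\bar c$ for every
$c\in Q(\mathbb G_{m,\cO})$. An element $q$ lies in $Q(\cO)$ if and
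only if $\sigma(q)$ lies in $Q(\kappa)$.
\end{proposition}

\begin{proof}
By Nisnevich descent we may assume that $\cO$ is henselian.
The homomorphism $c\mapsto c(u)$ is then surjective by
Lemma~\ref{sp:residue}. We must show that $c(u)=1$ implies $\bar c=1$.
Write $c=c_0r$, with $c_0\in Q(\cO)$ and $r\in Q_{-1}(\cO)$.
Taking residues gives $\bar r=1$, and $r(u)=c_0^{-1}$.

Consider the essentially smooth scheme
$\mathcal E=\Spec\cO[\lambda,v]/(\lambda v-u)$. Its divisors $v=0$ and
$\lambda=0$ are affine lines over $\kappa$, meeting at one point.
The section $r(v)$ has trivial residue along $v=0$, so it extends to
$q\in Q(\mathcal E)$. On $\lambda=0$ it equals $\bar r(v)=1$. On $v=0$
it is constant by $\A^1$-invariance, and hence equals $1$. The fiber
$\lambda=1$ is $\Spec\cO$, and there $q=c_0^{-1}$. The closed point of
this fiber lies on $v=0$, so $\bar c_0=1$. Thus $\sigma$ is well defined.

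Finally, $c_0r(u)$ is regular exactly when its residue $\bar r$ is
trivial, that is, when $\bar c_0\bar r$ is constant.
\end{proof}

In particular, let $z$ be a family over $k$, let $a_l\in\cO^\times$,
and let $e_l\in\Z$. With $\xi$ the coordinate on $\Gm$, we have
\begin{equation}\label{eq:leading}
 \sigma\bigl(z(a_1u^{e_1},\ldots,a_mu^{e_m})\bigr)
       =z(\bar a_1\xi^{e_1},\ldots,\bar a_m\xi^{e_m}).
\end{equation}

\section{Cosets and quotients}\label{sec:quotients}

Both results of this section follow from the triviality of torsors on
the complement of a smooth divisor in a henselian local scheme.

\begin{lemma}\label{quo:torsors}
If $S$ is henselian local, every $Q$-torsor on $S_u$ is trivial.
\end{lemma}

\begin{proof}
Put $R_d=\kappa\{u,u_2,\ldots,u_d\}$ and induct on $d$. For $d=1$ the
scheme $S_u$ is the spectrum of a field. In general the torsor is
trivial over $R_d[1/ua]$ for some $a\notin(u)$. After a substitution
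$u_j\mapsto u_j+u_d^{n_j}$ for $1<j<d$, we may assume that
$a(0,\ldots,0,u_d)\ne0$. By henselian Weierstrass preparation
\cite{Lafon}, $a$ is a unit times a monic polynomial
$p\in R_{d-1}[u_d]$, and $R_{d-1}[u_d]/(p)=R_d/(p)$.
Hence $\Spec R_d$ is a limit of \'etale neighborhoods of $\{p=0\}$ in
the affine line over $R_{d-1}$. Glue the given torsor to the trivial
torsor on $\{p\ne0\}$. This descends it to the affine line over
$R_{d-1}[1/u]$, where it is trivial by strong invariance and induction.
\end{proof}

\begin{proposition}\label{quo:cosets}
If $H\subset Q$ are strong groups, then $Q/H$ is unramified.
In particular, a section of $Q$ which lies generically in $H$ is a
section of $H$.
\end{proposition}

\begin{proof}
Let $q\in Q(V)$ lie generically in $H$. Its residues in
$H_{-1}\subset Q_{-1}$ are trivial at all points of codimension one.
Since $H$ is unramified, $q\in H(V)$. This proves the injectivity of
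restriction for $Q/H$.

By Nisnevich descent and noetherian induction, it remains to extend a
section $e$ of $Q/H$ across the closed point of a henselian local
scheme $S$ of dimension at least two. Choose $u$ as above.
By Lemma~\ref{quo:torsors} for $H$, the restriction of $e$ to $S_u$
lifts to $q\in Q(S_u)$. The section $e$ is regular at the generic point
of $S_0$. Over the henselization at that point, $q$ is therefore a
regular section times a rational section of $H$. Hence $\partial q$
lies generically in $H_{-1}$, and so it lies in $H_{-1}(S_0)$ by the
first paragraph. Lemma~\ref{sp:residue} gives $q\in q_0H(S_u)$ for
some $q_0\in Q(S)$. The class of $q_0$ extends $e$.
\end{proof}

\begin{proposition}\label{quo:quotient}
If $N$ is a normal strong subgroup of a strong group $Q$, then $Q/N$
is strong. Consequently the image of a homomorphism between strong
groups is strong.
\end{proposition}

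\begin{proof}
The sheaf $\bar Q=Q/N$ is $\A^1$-invariant and unramified. We first
show that a $\bar Q$-torsor $\cT$ on $\A^1_R$ is trivial when $R$ is a
field or a henselian discrete valuation ring as in
Proposition~\ref{sp:sigma}.

If $R$ is a field, $\cT$ is glued from trivial torsors on a dense open
set and on finitely many henselian local rings. The gluing sections
are defined over fields, so they lift to $Q$. Thus $\cT$ is induced
from a $Q$-torsor on $\A^1_R$, which is trivial.

Let $R$ be a valuation ring with uniformizer $u$ and residue field
$\kappa$. Choose a section $s$ of $\cT$ over the generic fiber. On the
henselization $S$ at a point of the special fiber, $s$ determines a
class in $\bar Q(S)\backslash\bar Q(S_u)$. By
Lemma~\ref{quo:torsors} for $N$, we have $\bar Q(S_u)=Q(S_u)/N(S_u)$.
Apply Lemma~\ref{sp:residue} to $Q$ and to $N$. It shows that
$\partial$ induces a bijection
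\[
 \bar Q(S)\backslash\bar Q(S_u)\xrightarrow{\ \sim\ }
       (Q_{-1}/N_{-1})(S_0),
\]
taking $r(u)$ to the class of $r|_{S_0}$. These local classes glue to a
section of $Q_{-1}/N_{-1}$ on $\A^1_\kappa$. That sheaf is
$\A^1$-invariant, so the section is represented by an element of
$Q_{-1}(\kappa)$. Lift it to $r\in Q_{-1}(R)$. Then $s\,r(u)^{-1}$ has
trivial local classes and extends to a section of $\cT$.

Now let $\cT$ be a torsor on $V\times\A^1$, and let $\cT_0$ be the
pullback of its restriction to $V\times0$. Over a generic point of
$V$, and over the henselization at each point of codimension one,
there is a unique isomorphism $\cT\cong\cT_0$ which is the identity
on the zero section. By uniqueness, the generic isomorphism is regular
at every point of codimension one of $V\times\A^1$. It extends because
$\bar Q$ is unramified.
\end{proof}

\section{Generation by torus families}\label{sec:generation}

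The strong subgroup generated by a set of sections is usually larger
than the subgroup they generate in the ordinary sense. For torus
families over the ground field, the two agree on fields.

\begin{theorem}\label{gen:theorem}
Fix any set of families over $k$ in a strong group $Q$. There is a
strong subgroup $H\subset Q$ such that, for every field extension
$K/k$, the group $H(K)$ is generated by their values over $K$.
\end{theorem}

\begin{proof}
Define $H(K)$ as stated. Let $H(V)$ consist of the sections of $Q(V)$
which belong to $H$ at every generic point of $V$. If $\cO$ is as in
Proposition~\ref{sp:sigma} and $q\in Q(\cO)\cap H(K)$, then
$\bar q=\sigma(q)(1)$ belongs to $H(\kappa)$ by \eqref{eq:leading}.
Iterate along a regular system of parameters. It follows that a
section in $H(V)$ belongs to $H$ at every point of $V$. Hence $H$ is a
subpresheaf. It is a subsheaf because Nisnevich covers split
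generically. By construction, sections of $Q/H$ are determined at
generic points.

To show that $Q/H$ is $\A^1$-invariant, it is therefore enough to show
that every $e\in(Q/H)(\A^1_K)$ is constant, where $K$ is a function
field. Represent $e$ generically by $q\in Q(K(t))$. Suppose that $q$ is
not regular on $\A^1_K$. Among the finitely many monic irreducible
polynomials at which it is not regular, choose $p$ of largest degree.
Over the henselization at $p$, the section $e$ lifts to $Q$. So $q$ is
there a regular section times a product of values, and
\eqref{eq:leading} gives
\[
 \sigma_p(q)=c\prod_l z_l(\bar a_l\xi^{e_l})^{\pm1},
       \qquad c\in Q(K[t]/(p)).
\]
Here each $z_l$ is one of the given families, and $\bar a_l\xi^{e_l}$
abbreviates a tuple of arguments. Lift all entries of $\bar a_l$ to
polynomials of degree less than $\deg p$, and put
\[
 h=\prod_l z_l(a_l\,p^{e_l})^{\pm1}\in H(K(t)).
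\]
Then $\sigma_p(qh^{-1})=c$, so $qh^{-1}$ is regular at $p$.
Moreover $h$ is regular at every other irreducible polynomial of
degree at least $\deg p$. After finitely many such replacements we
reach a representative in $Q(\A^1_K)=Q(K)$. Thus $e$ is constant.
\end{proof}

Relations between values can be made monomial. This turns an identity
over a function field into an identity on a torus, in which arbitrary
units can be substituted.

\begin{lemma}\label{gen:monomial}
Let $y,z_1,\ldots,z_s$ be families over $k$. Suppose that the generic
value $y(t_1,\ldots,t_m)$ is a product of values of the $z_l^{\pm1}$
over $K=k(t_1,\ldots,t_m)$. Then it is such a product in which every
argument is a monomial $c\,t_1^{e_1}\cdots t_m^{e_m}$, with
$c\in k^\times$. The resulting identity holds on $\Gm^m$.
\end{lemma}

\begin{proof}
Apply $\sigma$ for the $t_j$-adic valuation and then put $\xi=t_j$.
This is an endomorphism of $Q(K)$. By \eqref{eq:leading}, it replaces
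each argument by its lowest term in $t_j$. Do this for
$j=1,\ldots,m$. The generic value of $y$ is unchanged, and all
arguments become monomials. Both sides are now regular on $\Gm^m$,
and they agree generically.
\end{proof}

\section{A Nakayama lemma}\label{sec:nakayama}

We now show that a finitely generated $\rho$-trivial group cannot be
generated by its commutators with the ambient group. The source of
nilpotence is the following lemma.

\begin{lemma}\label{nak:long}
Let $P$ be a $\rho$-trivial strong group, and let $T\subset K^\times$
be a subgroup generated as a monoid by $s$ elements. Every family in
$P$ of weight greater than $s$ is trivial on arguments from $T$.
\end{lemma}

\begin{proof}
We may assume that no argument is $1$. Let $\ell$ be word length in
the given generators, and induct on $\sum_j(\ell(a_j)-1)$, for all
such families at once. If this sum is zero, all arguments are
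generators and two of them coincide. By \eqref{eq:two-slots}, one can
be replaced by $-1$, and the value is trivial.

Otherwise some argument, say the first, is a product $ab$ with
$\ell(ab)=\ell(a)+\ell(b)$ and $a,b\ne1$. The identity
\[
 z(t_1t_2,\ldots)=z(t_1,\ldots)\,z(t_2,\ldots)\,z'(t_1,t_2,\ldots)
\]
defines a family $z'$ whose weight is one greater than that of $z$.
At $(t_1,t_2)=(a,b)$, the induction hypothesis applies to all three
factors.
\end{proof}

\begin{theorem}\label{nak:theorem}
Let $P$ be a strong group with an action of $\K$, and put
$G=P\rtimes\K$. Suppose that:
\begin{enumerate}
\item $G$ is generated by $\K$ and finitely many families
$y_j\in P_{-m_j}(k_j)$ over finite extensions $k_j/k$;
\item no proper strong subgroup of $P$ contains $[P,G]$;
\item $P$ is $\rho$-trivial.
\end{enumerate}
Then $P=1$.
\end{theorem}

\begin{proof}
\emph{Reduction to families over $k$.}
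The hypotheses are stable under a finite extension $k'/k$. Indeed, for
a strong subgroup $H\subset G_{k'}$, put
\[
 H^\flat(V)=\{g\in G(V):g|_{V_{k'}}\in H(V_{k'})\}.
\]
The sheaf $G/H^\flat$ embeds in $V\mapsto(G_{k'}/H)(V_{k'})$, so
$H^\flat$ is strong. Every smooth $k'$-scheme $V$ is an open and closed
part of $V\times_kk'$. Thus $H^\flat=G$ implies $H=G_{k'}$, and
$H^\flat\supset P$ implies $H\supset P_{k'}$. This transfers (i)
and~(ii).

Choose a finite Galois extension $\widetilde k/k$ containing all
$k_j$, and induct on its degree. If $k_j\ne k$, the induction
hypothesis gives $P_{k_j}=1$, so $y_j=1$. We may therefore assume that
all $y_j$ are defined over $k$.

\emph{Commutator relations.}
We use an elementary fact. Let a group $\mathsf G$ be generated by a
symmetric set $\mathsf S$, and let $\mathsf P$ be the normal closure of
a subset $\mathsf S_0$. Put $\mathsf P_0=\mathsf P$ and
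$\mathsf P_{n+1}=[\mathsf P_n,\mathsf G]$. Then $\mathsf P_n$ is
generated by the left-normed commutators
\begin{equation}\label{eq:commutators}
 [s_0,s_1,\ldots,s_l],\qquad
 s_0\in\mathsf S_0,\quad s_1,\ldots,s_l\in\mathsf S,\quad l\ge n.
\end{equation}
Indeed, $s^{-1}ws=w[w,s]$ shows that these elements generate a normal
subgroup, which is central modulo the corresponding subgroup for $n+1$.

Let $\mu$ be the family $[t_1][t_2]$ in $\K$. By
Theorem~\ref{gen:theorem} and (i), the group $G(K)$ is generated by
the values of $\mu$ and the $y_j$, for every field $K$. Hence $P(K)$ is
the normal closure of the values of the $y_j$. For
$x_1,\ldots,x_l\in\{\mu^{\pm1},y_1^{\pm1},y_2^{\pm1},\ldots\}$, form
the commutator
\[
 w=[y_j,x_1,\ldots,x_l]
\]
using disjoint sets of variables. It is a family in $P$ of weight
greater than $l$. By \eqref{eq:commutators}, the values of these
families with $l\ge1$ generate $[P(K),G(K)]$.
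Theorem~\ref{gen:theorem} gives a strong subgroup of $P$ with exactly
these field points. It contains $[P,G]$ by
Proposition~\ref{quo:cosets}, so it equals $P$ by (ii).

Apply Lemma~\ref{gen:monomial} to each $y_j$. We obtain finitely many
identities on tori,
\begin{equation}\label{eq:relations}
 y_j(t)=\prod_\nu w_{j\nu}(c_{j\nu}t^{e_{j\nu}})^{\pm1},
\end{equation}
where each $w_{j\nu}$ is a commutator family with $l\ge1$ and its
arguments are monomials.

\emph{Nilpotence.}
Put $K=k(t_1,\ldots,t_m)$ with $m=\max m_j$. Let $T\subset K^\times$ be
the subgroup generated by the $t_l$ and the finitely many constants in
\eqref{eq:relations}. Let $\mathsf G\subset G(K)$ be generated by the
values of $\mu$ and the $y_j$ on arguments from $T$. Let $\mathsf P$
be the normal closure in $\mathsf G$ of these values of the $y_j$.

Substituting elements of $T$ into \eqref{eq:relations} keeps all
arguments in $T$. Therefore $\mathsf P=[\mathsf P,\mathsf G]$, and
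$\mathsf P=\mathsf P_n$ for every $n$. By \eqref{eq:commutators},
$\mathsf P_n$ is generated by values on $T$ of families in $P$ of
weight greater than $n$. These are trivial for large $n$, by (iii) and
Lemma~\ref{nak:long}. Thus $\mathsf P=1$. In particular the generic
value of each $y_j$ is trivial, so $y_j=1$ and $P=1$.
\end{proof}

\section{Projections and finite models}\label{sec:geometry}

We return to the complement $X$ and establish the finiteness needed in
Theorem~\ref{nak:theorem}. Write $i=(f,g,h)$ in coordinates $(x,y,z)$.
After a permutation and a translation, we may assume that $f$ is
nonconstant and $h\ne0$.

\begin{lemma}\label{geom:connected}
The space $X$ has a rational point and is $\A^1$-connected.
\end{lemma}

\begin{proof}
Let $K/k$ be a field extension and let $s$ be a closed point of
$\A^1_K$. The plane $x=s$ meets $C$ in at most $\deg f$ points. It has
a $\kappa(s)$-point outside $C$, since even over a finite field a line
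has fewer points than a plane.

Given two points of $X(K)$ with different first coordinates, we
construct a section $s\mapsto(s,a(s),b(s))$ of $X_K\to\A^1_K$ through
them. Consider the finite set consisting of their first coordinates
and of all $s$ with $|\kappa(s)|\le\deg f$. Over each such $s$
prescribe a $\kappa(s)$-point outside $C$, using the given points where
appropriate. Choose a polynomial $a$ with the prescribed values and
with $a(f)\ne g$. The surface $y=a(x)$ meets $C$ over finitely many
further points $s$. For each of them $|\kappa(s)|>\deg f$, so some
value of $b(s)$ avoids $C$. Choose $b$ by interpolation.

Two points with the same first coordinate can be joined through a
third. Thus $X$ is $\A^1$-chain connected, hence $\A^1$-connected
\cite[Proposition~2.2.7]{AM11}.
\end{proof}

Fix a rational basepoint. Put $G=\pi_1X$ and
$P=\ker(\phi_*:G\to\K)$.

\begin{proposition}\label{geom:meridian}
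The normal map has a pointed section $\mu:M\to X$ in the motivic
homotopy category, so $G=P\rtimes\K$. No proper strong subgroup of $P$
contains $[P,G]$.
\end{proposition}

\begin{proof}
Purity identifies $\Sigma\phi$ with the map of Thom spaces
$C_+\wedge\Sigma^2\Gm^{\wedge2}\to\Sigma^2\Gm^{\wedge2}$, which is an
equivalence. Hence $\phi$ is an isomorphism on cohomology with
coefficients in any strict sheaf $A$. In degree one this reads
\begin{equation}\label{eq:abelianization}
 \Hom(\K,A)\xrightarrow{\ \sim\ }\Hom(G,A).
\end{equation}
The cokernel of $\phi_*$ is strict by Proposition~\ref{quo:quotient},
so it vanishes. By (M3), the map $[M,X]_*=G_{-2}(k)\to\K_{-2}(k)=[M,M]_*$
is surjective. A lift of the identity gives $\mu$.

If a strong subgroup $N\subset P$ contains $[P,G]$, then
$G/N=(P/N)\times\K$, and $P/N$ is strict by
Proposition~\ref{quo:quotient}. The projection $G\to P/N$ factors
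through $\phi_*$ by \eqref{eq:abelianization}. Thus $P=N$.
\end{proof}

By an \emph{elementary wedge} we mean a finite wedge of spaces
$\Sigma\Gm^{\wedge m}\wedge(\Spec k')_+$, with $k'/k$ finite. The
integers $m\ge0$ are its \emph{weights}. The first assertion below is
the gluing argument of \cite[Lemma~5.1]{FD26}.

\begin{lemma}\label{geom:open-line}
Let $V$ be a nonempty open subscheme of $\A^1_{k'}$, with $k'/k$ finite.
\begin{enumerate}
\item Every map from $V$ to a pointed connected motivic space is
null-homotopic.
\item The space $\Sigma V_+$ is an elementary wedge.
\item If $V'\subset V\times\A^1$ is a closed curve isomorphic to an
open subscheme of $\A^1_{k'}$, then
$\Sigma\bigl((V\times\A^1)\setminus V'\bigr)_+$ is an elementary wedge.
\end{enumerate}
\end{lemma}

\begin{proof}
The map in (i) is null at the generic point, hence on a dense open
$V_0\subset V$. Glue it to the constant map on
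$\A^1_{k'}\setminus(V\setminus V_0)$. It then extends to $\A^1_{k'}$,
and so it is null.

Let $E$ be $\A^1_{k'}$ or $V\times\A^1$, and let $E'\subset E$ be a
smooth divisor with trivial normal bundle. In the cofiber sequence
$(E\setminus E')_+\to E_+\to\Sigma\Gm\wedge E'_+$, the second map is
null by (i). Hence
\[
 \Sigma(E\setminus E')_+\simeq\Sigma E_+\vee(\Sigma\Gm\wedge E'_+).
\]
The first choice of $E$ proves (ii), and the second then proves (iii).
\end{proof}

\begin{proposition}\label{geom:model}
There are open subschemes $U\subset U_1\subset X$ with the following
properties.
\begin{enumerate}
\item The inclusion $U\to X$ is null-homotopic.
\item The quotient $W=U_1/U$ is an elementary wedge of positive weights.
\item The closed set $X\setminus U_1$ is a finite disjoint union of
curves $B_p$, each open in a vertical line $\{p\}\times\A^1$.
The $\K$-torsor classified by $X\to M\to B\K$ is trivial on an open
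neighborhood of each $B_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma\subset\A^2$ be the image of the finite map $(f,g)$. It is
finite over the $x$-line and rational by L\"uroth's theorem. Choose a
dense open $V$ of the $x$-line, with complement $Z$, such that
$\Gamma_V$ is isomorphic to an open subscheme of $\A^1_k$ and $h$ has
no zero over $V$. Subscripts denote inverse images under $x$. Put
\[
 U=\bigl((V\times\A^1)\setminus\Gamma_V\bigr)\times\A^1,
 \qquad U_1=X\setminus(\Gamma_Z\times\A^1).
\]

Scaling $z$ deforms the inclusion of $U$ into
$V\times\A^1\times\{0\}$, which is contained in $X$. Now (i) follows
from Lemma~\ref{geom:open-line}(i).

The complement of $U$ in $U_1$ is the disjoint union of the smooth
principal divisors
\[
 Y_1=(\Gamma_V\times\A^1)\setminus C_V,\qquad
 Y_2=\bigl((Z\times\A^1)\setminus\Gamma_Z\bigr)\times\A^1.
\]
Purity gives $W\simeq\Gm\wedge(\Sigma Y_{1+}\vee\Sigma Y_{2+})$.
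Parts (iii) and (ii) of Lemma~\ref{geom:open-line} apply to $Y_1$ and
$Y_2$, respectively. This proves (ii).

For a closed point $p\in\Gamma_Z$, put
$B_p=(\{p\}\times\A^1)\setminus C$. The Euclidean algorithm in
$\kappa(p)[z]$ carries the restriction of the row $(F_1,F_2)$ to a row
$(d,0)$ by elementary operations. Lift these operations to
$k[x,y,z]$. They give generators $F_1',F_2'$ whose normal map is
$\A^1$-homotopic to $\phi$. The open set $\{F_1'\ne0\}$ contains $B_p$
and maps into $\Gm\times\A^1\subset M$, where every $\K$-torsor is
trivial. This proves (iii).
\end{proof}

By (i), there is a pointed map $r:X/U\to X$ whose composite with
$X\to X/U$ is homotopic to the identity. We draw two conclusions.

\begin{corollary}\label{geom:generation}
The group $G$ is generated by $\K$ and finitely many families in $P$
over finite extensions of $k$.
\end{corollary}

\begin{proof}
The composite $W\to X/U\to X\to BG$ is given by finitely many families
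$x_j$ in $G$. Let $H\subset G$ be a strong subgroup containing them.
Then $W\to BG$, and hence $U_1\to BG$, lifts to $BH$. Such a lift is a
section of the associated $G/H$-bundle. It extends across the curves
$B_p$ by Proposition~\ref{quo:cosets}. Thus $X\to BG$ lifts to $BH$.
This gives a $G$-fixed point of $G/H$, so $H=G$. The families
$x_j\cdot(\mu_*\phi_*x_j)^{-1}$ therefore have the required property.
\end{proof}

A \emph{$G$-module} or \emph{$\K$-module} will mean a strict sheaf $A$
with an action of that group. It defines a local system on $X$.
The homotopy orbits of the action on $B^nA$ form a motivic space by
(M2). Hence cohomology with these coefficients depends only on the
motivic homotopy type over $BG$ or $B\K$.

\begin{corollary}\label{geom:cohomology}
For a $\K$-module $A$, one has $H^n(X,A)=0$ for $n\ge3$, and
$H^2(M,A)=0$. The functor $A\mapsto H^2(X,A)$ commutes with products.
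It is a natural quotient of a finite sum
$\bigoplus_jA_{-m_j}(k_j)$, with $m_j\ge1$ and $k_j/k$ finite.
\end{corollary}

\begin{proof}
Consider an elementary wedge mapping to $B\K$. Its local system is
trivial on the two cones of the suspension. By Mayer--Vietoris and
(M3), its cohomology relative to the basepoint is concentrated in
degree one, where it is a finite sum of groups $A_{-m}(k')$.
This applies to $M$ and to $W$; call the latter sum $C^1(A)$.

Pull the local system back to $X/U$ along $r$. Excision identifies
$H^n(X/U,W;A)$ with $\bigoplus_pH^n_{B_p}(X,A)$.
By Proposition~\ref{geom:model}(iii) and purity, each summand is the
reduced cohomology of $\Sigma^2\Gm^{\wedge2}\wedge B_{p+}$ with
untwisted coefficients. By Lemma~\ref{geom:open-line}(ii), the sum
vanishes for $n\ne2$. For $n=2$ it is a finite sum $C^2(A)$ of groups
$A_{-m}(k')$ with $m\ge2$. The long exact sequence gives
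\[
 H^2(X/U,A)=\coker\bigl(C^1(A)\to C^2(A)\bigr),\qquad
 H^n(X/U,A)=0\quad(n\ge3).
\]
These identifications are natural in $A$, and $C^1,C^2$ commute with
products. Finally, $H^n(X,A)$ is a natural retract of $H^n(X/U,A)$.
\end{proof}

\section{Periodicity of the fiber}\label{sec:periodicity}

Let $\cF$ be the homotopy fiber of $\phi$. Since $\phi$ has a section,
$\cF$ is connected and $\pi_n\cF=\ker(\pi_nX\to\pi_nM)$. In particular
$\pi_1\cF=P$. We apply the Nakayama lemma twice, first to $P$ and then
to cohomology classes.

\begin{proposition}\label{per:onto}
One has $P=\rho P$. Consequently $P$ acts trivially on every
$\rho$-trivial $G$-module.
\end{proposition}

\begin{proof}
The subgroup $\rho P$ is normal in $G$. By
Proposition~\ref{quo:quotient}, both $\rho P$ and $P/\rho P$ are
strong. The latter is $\rho$-trivial by exactness of contraction.
Corollary~\ref{geom:generation} and Proposition~\ref{geom:meridian}
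give hypotheses (i) and (ii) of Theorem~\ref{nak:theorem} for $G$,
and they pass to $(P/\rho P)\rtimes\K$. Hence $P/\rho P=1$.

Let $a$ be a section of a $G$-module $A$. Locally a section of $P$ is
$p(-1)$ with $p\in P_{-1}$. Then $p(t)a-a$ is a section of $A_{-1}$,
so $p(-1)a-a$ lies in $\rho A$.
\end{proof}

\begin{proposition}\label{per:vanishing}
Let $A$ be a $G$-module such that $\rho A$ is $\rho$-trivial. Then
$H^n(X,A)=0$ for all $n\ge2$.
\end{proposition}

\begin{proof}
The submodule $\rho A$ and the quotient $A/\rho A$ are $\rho$-trivial.
We may therefore assume that $A$ is $\rho$-trivial. It is then a
$\K$-module by Proposition~\ref{per:onto}, and only $n=2$ remains by
Corollary~\ref{geom:cohomology}. The class of $\rho$-trivial
$\K$-modules is closed under submodules, quotients, and products.

We claim that $H^2(X,-)$ is exact on this class. An element of
$H^1(X,A)$ is represented by a homomorphism $G\to A\rtimes\K$ over
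$\K$. This maps $P=\rho P$ into $\rho A=0$, so the element comes from
$H^1(M,A)$. Since $H^2(M,-)=0$, all connecting maps from $H^1(X,-)$ to
$H^2(X,-)$ vanish. Together with $H^3(X,-)=0$, this proves the claim.

Fix $\theta\in H^2(X,A)$. Let $A_0$ be the intersection of all
submodules $A'$ such that $\theta$ vanishes in $A/A'$. Then $A/A_0$
embeds in the product of these quotients. Since $H^2(X,-)$ is exact
and commutes with products, $\theta$ vanishes in $A/A_0$. Thus $\theta$
comes from a class $\theta_0\in H^2(X,A_0)$, and $\theta_0$ comes from
no proper submodule of $A_0$.

We verify the hypotheses of Theorem~\ref{nak:theorem} for
$A_0\rtimes\K$. By Corollary~\ref{geom:cohomology}, $\theta_0$ is
represented by finitely many families in $A_0$. It comes from any
submodule containing them, so no proper submodule does. This is (i).
If $\K$ acts trivially on $A_0/A'$, then
$H^2(X,A_0/A')=H^2(M,A_0/A')=0$, because $\Sigma\phi$ is an
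equivalence. So $\theta_0$ comes from $A'$, and $A'=A_0$. This is (ii),
and (iii) holds by assumption. Hence $A_0=0$ and $\theta=0$.
\end{proof}

The remaining arguments use obstruction theory in the $\infty$-topos
of Nisnevich sheaves. A map whose fibers are locally $B^nA$, with
$n\ge1$ and $A$ abelian, has a section exactly when its class in
$H^{n+1}$ of the base, with local coefficients, vanishes
\cite[Section~7.2.2]{HTT}. A local system on the connected space $X$
is given by an action of $G$. If the fibers are connected, a section
can be made pointed, since $\Spec k$ is a point of the Nisnevich site.

\begin{theorem}\label{per:theorem}
All homotopy sheaves of $\cF$ are $\rho$-periodic.
\end{theorem}

\begin{proof}
\emph{The fundamental sheaf.}
By Proposition~\ref{per:onto} and Lemma~\ref{rem:rho}, the map $\rho$
gives an extension of strong groups
\[
 1\longrightarrow A\longrightarrow P_{-1}\rtimes\K
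   \longrightarrow P\rtimes\K=G\longrightarrow1
\]
with abelian $\rho$-trivial kernel. The obstruction to lifting
$X\to BG$ to $B(P_{-1}\rtimes\K)$ lies in $H^2(X,A)$, which vanishes by
Proposition~\ref{per:vanishing}. Thus the extension splits. The
splitting commutes with the projections to $\K$, so it restricts to a
section of $\rho:P_{-1}\to P$. By Lemma~\ref{rem:rho}, $P$ is
$\rho$-periodic.

\emph{The higher sheaves.}
The section $\mu$ makes $X$ a pointed object over $M$. Form its
fiberwise $\Gm$-loop space $\cY\to M$, that is, the internal pointed
mapping object from $\Gm\times M$ to $X$ in sheaves over $M$. Its fiber
is $\Omega_{\Gm}\cF$. Evaluation at $-1$ is a map $e:\cY\to X$ over
$M$, whose fiber is
\[
 \Phi=\operatorname{fib}\bigl(\Omega_{\Gm}\cF\to\cF\bigr).
\]
By (M3) and the first step, $\Phi$ is connected, and for $n\ge1$
there are exact sequences
\[
 0\longrightarrow\coker(\rho\text{ on }\pi_{n+1}\cF)
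  \longrightarrow\pi_n\Phi
  \longrightarrow\ker(\rho\text{ on }\pi_n\cF)\longrightarrow0.
\]
For $n=1$ the last term is trivial, so every $\pi_n\Phi$ is abelian
and strict. Both outer terms are $\rho$-trivial. Hence
$\rho(\pi_n\Phi)$ lies in the first term and is $\rho$-trivial.

Construct a section of $e$ along its relative Postnikov tower. At the
$n$th stage the obstruction lies in $H^{n+1}(X,\pi_n\Phi)$, for some
action of $G$ on $\pi_n\Phi$. These groups vanish by
Proposition~\ref{per:vanishing}. Postnikov towers of Nisnevich sheaves
converge \cite[Section~1.1]{Bachmann24}, so $e$ has a pointed section.
It is a map over $M$, and on the homotopy sheaves of the fibers it
gives sections of $\rho:(\pi_n\cF)_{-1}\to\pi_n\cF$.
Lemma~\ref{rem:rho} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{rem:cartesian} to $\cF\to X\to M$, using
Theorem~\ref{per:theorem}. If $k$ is not formally real, then $\Lr X$
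and $\Lr M$ are contractible, so $\phi$ is an equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sheaves}]
The sign identifies $\Lr\Gm$ with $S^0$. Hence $\Lr M$ is the constant
circle on $\Sper k$, and the induced map $\K\to\underline\Z$ has the
stated values on symbols. The stalks of $\Lr X$ are the aspherical
spaces $X(k_\alpha)$. Since $\Sper k$ is profinite, it follows that
$\Omega\Lr X$ is the discrete sheaf $\underline\Pi$. The map
$\Pi\to\Z$ is abelianization, because $\Sigma\phi$ is an equivalence.
Looping the cartesian square of Theorem~\ref{thm:main} gives
\[
 \Omega X\simeq\Omega M\times_{\underline\Z}\underline\Pi.
\]
Both $\underline\Z$ and $\underline\Pi$ are discrete. Therefore
$\pi_1X=\K\times_{\underline\Z}\underline\Pi$, and $\phi$ is an
isomorphism on $\pi_n$ for $n\ge2$. The kernel $P$ is
$\underline{\Pi'}$, and $\mu$ splits the extension.
\end{proof}

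\end{document}
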